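\documentclass[aps,pre,onecolumn,eqsecnum,notitlepage]{revtex4-1}
\usepackage{amsmath,amssymb}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\Eb}{\mathsf{E}_{\rm b}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Nonlinear driven dissipative chains beyond local equilibrium:\\ hydrodynamic limit and path probabilities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the macroscopic behavior of the boundary-driven dissipative Kipnis-Marchioro-Presutti chain from its microscopic dynamics, with no closure assumption. The collision rate is an arbitrary power $\beta\ge0$ of the pair energy. We prove that the energy density follows the smooth positive solutions of a nonlinear reaction-diffusion equation, up to a probability which is exponentially small in the system size. We also prove that the probability of staying close to any other smooth positive history is governed by the action of macroscopic fluctuation theory, with Gaussian current noise and noiseless dissipation. The dissipation coefficient and the Einstein relation predicted by the local equilibrium approximation are exact. The predicted diffusivity and mobility are exact only for $\beta=0$ and $\beta=1$, and they are too large by a factor which diverges with $\beta$. The proof rests on a pointwise inequality that controls at once the non-gradient current, the irreversible collisions and the large energies.
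\end{abstract}

\maketitle

\section{Introduction}

Granular layers, reacting mixtures and many other media lose energy in the bulk while receiving it through their walls. On large scales they obey reaction-diffusion equations, and macroscopic fluctuation theory (MFT) assigns a probability to each history of the density once a few transport coefficients are known \cite{MFT}. The fluctuating hydrodynamic equation is an input of this theory. It is therefore important to have nonlinear dissipative models for which it can be established from the dynamics.

Prados, Lasanta and Hurtado \cite{PLH} proposed a natural family of candidates, built on the Kipnis-Marchioro-Presutti (KMP) model \cite{KMP}. Neighboring sites collide at a rate which depends on their total energy, lose a small fraction of it, and share the rest at random. Within a local equilibrium approximation, these authors obtained
\be\label{fh}
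\partial_t\rho=-\partial_x j-\nu R(\rho),\qquad j=-D(\rho)\partial_x\rho+\sqrt{\sigma(\rho)/L}\;\dot w ,
\ee
where $L$ is the system size and $\dot w$ is a space-time white noise. For a collision rate proportional to the power $\beta$ of the pair energy they found $R=\rho^{\beta+1}$, $D=(\beta+3)\rho^\beta/6$ and $\sigma=2\rho^2D$. The path weight of Eq.~(\ref{fh}) was then used to study the statistics of the dissipated energy \cite{HLP}.

There are three obstacles to a proof. First, the microscopic current is in general not a discrete gradient, so corrections of order $L^{-1}$ to local equilibrium contribute to $D$ \cite{Varadhan,Spohn}. Second, the rates are unbounded and vanish at zero energy, and the current and its variance have no exponential moments when $\beta>0$. The usual entropy estimates thus fail to control large energies. Third, an inelastic collision cannot be reversed.

Much has been learned about conservative energy exchange models. Sasada proved a sharp spectral gap estimate, as a first step toward their hydrodynamic limit \cite{gap}. She also showed, for square-root rates, that the Green-Kubo conductivity equals its static part only in the gradient case \cite{Sasada}. Gaspard and Gilbert have recently bounded this conductivity from both sides \cite{GG}. Peng, Deng and Zou have proved Fourier's law for the \emph{stationary state} of a non-gradient chain with square-root rates \cite{PDZ}, which is the closest result to ours. Time-dependent limits are known for gradient models \cite{FIS,FGHS}. Large deviations of the linear KMP model were analyzed in Ref.~\cite{BGL} and, recently, by Heydecker \cite{Heydecker}, who finds pathological trajectories of finite cost in dimension $d\ge2$. Quastel \cite{Quastel} obtained dynamical large deviations for a non-gradient Ginzburg-Landau model. We know of no proof of the time-dependent hydrodynamic limit, or of the MFT path weight, for a non-gradient chain of the present type, even without dissipation.

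In this work we prove both, for every $\beta\ge0$, every dissipation coefficient $\nu\ge0$ and arbitrary bath temperatures. The probability of each smooth positive history is shown to be the one given by Eq.~(\ref{fh}), with $R=\rho^{\beta+1}$ and $\sigma=2\rho^2D$, but with $D$ equal to the Green-Kubo diffusivity.

The argument builds on several known ideas. We compare the state of the system with a corrected local equilibrium state, as in the relative entropy method \cite{Yau,FUY}, and we tilt the rates as in Ref.~\cite{KOV}. The comparison is made in an $L^p$ norm whose exponent varies in time, a device due to Gross \cite{Gross}. The equilibrium part adapts Varadhan's treatment of boundary terms \cite{Varadhan,KL}. Large energies are controlled by using partial sums of the energy as weights. This goes back to the $H^{-1}$ estimates for stick processes \cite{FIS}, and it is used in the stationary setting in Ref.~\cite{PDZ}. The new element is the pointwise bound (\ref{key}), which combines these tools for an irreversible, time-dependent problem and needs no a priori moment estimate.

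Section~\ref{model} defines the model. Section~\ref{hydro} introduces the transport coefficients and states the two main results, which are proved in Sec.~\ref{fluct}. Section~\ref{compare} compares them with the local equilibrium approximation, and Sec.~\ref{concl} discusses their scope. The two technical steps are carried out in the appendices.

\section{The nonlinear dissipative KMP chain}\label{model}

Each site $l=1,\dots,L-1$ carries an energy $\eta_l\ge0$. The baths are represented by two further energies $\eta_0$ and $\eta_L$. These are independent of the chain and exponentially distributed with means $T_->0$ and $T_+>0$, and $\Eb$ denotes the average over them. The pair $l$, with $0\le l\le L-1$, consists of the sites $l$ and $l+1$. Its energy is $\Sigma_l=\eta_l+\eta_{l+1}$. A collision of this pair changes $\eta$ into the configuration $\eta^+$ with
\be\label{coll}
\eta^+_l=z\alpha\Sigma_l,\qquad \eta^+_{l+1}=(1-z)\alpha\Sigma_l,\qquad \alpha=1-\frac{\nu}{2L^2},
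\ee
where $z$ is uniform in $[0,1]$. The generator, acting on functions of $\eta_1,\dots,\eta_{L-1}$, is
\be\label{gen}
\mathcal{L}A=L^2\,\Eb\sum_{l=0}^{L-1}f_l\int_0^1dz\,[A(\eta^+)-A(\eta)],\qquad f_l=\frac{2\,\Sigma_l^{\beta}}{\Gamma(\beta+3)},
\ee
with $\beta\ge0$ and $\nu\ge0$. This is the continuous-time version of the power-law model of Ref.~\cite{PLH}, in the same macroscopic time units. The two boundary pairs follow the same rate law as the bulk ones.

We will also need some equilibrium notation. The average over independent exponential energies of mean $y$ on the infinite lattice is $\la\cdot\ra_y$, and $\la\cdot\ra=\la\cdot\ra_1$. The operator $\tau_k$ shifts the support of a function by $k$ sites. A \emph{local} function depends on finitely many energies and is bounded by a polynomial. Let $\Pi_l$ be the average over an elastic collision of pair $l$, that is, over $z$ in Eq.~(\ref{coll}) with $\alpha=1$, and let $\nabla_l=1-\Pi_l$. In equilibrium, $\Pi_l$ is the conditional average given $\Sigma_l$ and the energies outside the pair. Hence $\Pi_l$ and $\nabla_l$ are orthogonal projections which commute with multiplication by $f_l$.

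\section{Hydrodynamic description}\label{hydro}

\subsection{Transport coefficients}

The mean elastic current across pair $l$ is $-f_l\omega_l$, with $\omega_l=(\eta_{l+1}-\eta_l)/2$. We introduce the scalar product $(\xi,\xi')_y=\la f_0\,\xi\xi'\ra_y$, with norm $\|\cdot\|_y$, and write $\mathcal{D}F=\sum_k\nabla_0\tau_kF$ for local $F$. The variational form of the Green-Kubo formula \cite{Varadhan,Spohn} is
\be\label{kappa}
\kappa=\inf_{F\ {\rm local}}\|\omega_0+\mathcal{D}F\|_1^2 .
\ee
The number $\kappa$ depends only on $\beta$. We define
\be\label{coef}
D(\rho)=\kappa\rho^\beta,\qquad \sigma(\rho)=2\kappa\rho^{\beta+2},\qquad R(\rho)=\rho^{\beta+1},
\ee
and we abbreviate $\chi=\sigma/2$ and $\Phi(\rho)=\kappa\rho^{\beta+1}/(\beta+1)$.

Let $h_l$ be a constant multiple of $\eta_l^{\beta+1}$, and put $\theta_l=(h_{l+1}-h_l)/f_l$. Then $\Pi_l\theta_l=0$ and $|\theta_l|\le C\Sigma_l$. The sum $\sum_k\la(h_1-h_0)\tau_kF\ra_y$ telescopes to zero, so
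\be\label{orth}
(\theta_0,\mathcal{D}F)_y=0,\qquad (\theta_0,\omega_0)_y=\la(\eta_0-y)h_0\ra_y .
\ee
The Schwarz inequality now gives $\kappa\ge(\theta_0,\omega_0)_1^2/\|\theta_0\|_1^2$, a simple instance of the complementary principle discussed in Ref.~\cite{GG}. The choice $F=0$ gives an upper bound. Both are evaluated by noting that $\eta_0/\Sigma_0$ is uniform and independent of $\Sigma_0$, and that $\la\Sigma_0^k\ra=\Gamma(k+2)$:
\be\label{bounds}
\frac{(\beta+1)^2}{(\beta+2)^2(\beta+3)}\left[\frac1{2\beta+3}-\frac{\Gamma(\beta+2)^2}{\Gamma(2\beta+4)}\right]^{-1}\le\kappa\le\kappa_{\rm LE}\equiv\frac{\beta+3}{6}.
\ee
In particular $\kappa>0$. From now on we fix
\be\label{hdef}
h_l=\frac{\kappa\,\eta_l^{\beta+1}}{(\beta+1)\Gamma(\beta+2)},\qquad\text{so that}\qquad \la h_0\ra_y=\Phi(y),\quad(\theta_0,\omega_0)_y=\chi(y).
\ee

For $\beta=0$ and $\beta=1$ one has $\theta_l=\omega_l$. In general these two fields can be made almost equal by bounded corrections, simultaneously at all densities in a given range. The precise statement, proved in Appendix~\ref{apa}, is the following. Given $0<\epsilon<1$ and $K>0$, there are an integer $m$ and compactly supported functions $F,\zeta^1,\dots,\zeta^{m-1}$ of $(\eta_1,\dots,\eta_m)\in[0,\infty)^m$, with $F$ Lipschitz and the $\zeta^j$ continuous, such that
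\be\label{div}
\Pi_j\zeta^j=0,\qquad\sum_{j=1}^{m-1}f_j\zeta^j=0 .
\ee
Moreover, the corrected fields $\hat\omega=\omega_0+\mathcal{D}F$ and $\hat\theta=\theta_0+\sum_j\tau_{-j}\zeta^j$ satisfy
\be\label{corr}
\bigl|(\xi,\xi')_y-\chi(y)\bigr|\le y^{\beta+2}\bigl(\epsilon+C_0\one\{y>K\}\bigr)\qquad\text{for }\xi,\xi'\in\{\hat\omega,\hat\theta\},\ y>0,
\ee
where $C_0$ depends only on $\beta$.

\subsection{Typical evolution and probability of a history}

We call $\rho(x,t)$ a \emph{regular history} if it is smooth and strictly positive on $[0,1]\times[0,t_f]$, with $\rho(0,t)=T_-$ and $\rho(1,t)=T_+$. For a smooth field $A$ we write $A_l=A(l/L,t)$ and $A'=\partial_xA$. The distance from a configuration to the history is measured by
\be\label{dist}
d_t(\eta)=\max_{1\le l<L}\Bigl|\frac1L\sum_{k=1}^l(\eta_k-\rho_k)\Bigr| .
\ee
The tube $\mathcal{T}_\delta$ is the event that $d_t(\eta(t))\le\delta$ for all $t\le t_f$. We denote by $P$ the law of the process (\ref{gen}) started from independent exponential energies with means $\rho(l/L,0)$. The action associated with Eq.~(\ref{fh}) is
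\be\label{action}
I[\rho]=\min_j\int_0^{t_f}\!dt\int_0^1\!dx\,\frac{[j+D(\rho)\rho']^2}{2\sigma(\rho)},\qquad\text{subject to}\quad\partial_t\rho=-\partial_xj-\nu R(\rho).
\ee

Our main results are as follows. \emph{For every regular history there are positive constants $c$, $C$ and $\delta_0$, depending only on $\beta$, $\nu$ and the history, such that for $0<\delta\le\delta_0$ and $L\ge L_0(\delta)$:}

(i) \emph{If $\rho$ solves the hydrodynamic equation}
\be\label{pde}
\partial_t\rho=\partial_x[D(\rho)\partial_x\rho]-\nu R(\rho),
\ee
\emph{then}
\be\label{main1}
P(\mathcal{T}_\delta)\ge1-e^{-c\delta^2L}.
\ee

(ii) \emph{Whether or not $\rho$ solves Eq.~(\ref{pde}),}
\be\label{main2}
\Bigl|\frac1L\ln P(\mathcal{T}_\delta)+I[\rho]\Bigr|\le C\delta .
\ee

Regular solutions of Eq.~(\ref{pde}) exist for all times when the initial profile is smooth, positive and compatible to all orders with the boundary conditions. Indeed, the maximum principle keeps $\rho$ below its initial maximum and above the solution of $\dot\rho=-\nu R(\rho)$ started from its initial minimum, so the theory of uniformly parabolic equations applies \cite{LSU}.

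\section{Fluctuations of the energy field}\label{fluct}

We fix a regular history and set $\lambda=1/\rho$. The constraint in Eq.~(\ref{action}) determines $j$ up to a function of time, and the minimizer satisfies $\int_0^1dx\,(j+D\rho')/\sigma=0$. Thus $j+D\rho'=\sigma H'$ for a smooth field $H$ which vanishes at $x=0,1$, and
\be\label{Heq}
\partial_t\rho=-\partial_x[\chi(\rho)(\lambda'+2H')]-\nu R(\rho),\qquad I[\rho]=\int_0^{t_f}\!dt\int_0^1\!dx\,\chi(\rho)H'^2 .
\ee
We take $F$ and $\zeta^j$ as in Eqs.~(\ref{div}) and (\ref{corr}), with $K=2\max\rho$ and with $\epsilon$ to be chosen later. Constants $c$ and $C$ depend only on $\beta$, $\nu$ and the history. Constants $C_\epsilon$ may also depend on $\epsilon$. None of them depends on $L$ or $\delta$, and they may change from line to line.

\subsection{Tilted dynamics and reference state}

For a smooth field $A$ we define
\be\label{XA}
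X[A]=\sum_{k=0}^LA_k\eta_k+\frac1L\sum_{k=1}^{L-m-2}A'_k\,\tau_kF,\qquad W=X[H],\qquad\psi_t=e^{-X[\lambda]}\prod_{k=0}^L\lambda_k .
\ee
The second sum is bounded by $C_\epsilon$ and involves only the sites $2,\dots,L-2$. Therefore $W$ does not depend on the bath energies. Also, $\psi_t$ contains the two bath densities as factors, and it differs from the local equilibrium density by a bounded factor. Chernoff's bound for each partial sum in Eq.~(\ref{dist}) gives
\be\label{tail}
\int\psi_t\,\one\{d_t>x\}\le C_\epsilon L\,e^{-2\gamma Lx^2},\qquad0\le x\le1,
\ee
with $\gamma>0$ depending only on $\max\rho$. Here and below, $\int$ without a differential is the Lebesgue integral over $\eta_0,\dots,\eta_L$.

It is convenient to use a tube which is piecewise constant in time. We divide $[0,t_f]$ into finitely many intervals $[t_i,t_{i+1})$, on each of which $\rho$ varies by at most $\delta$. During such an interval we kill the process if it is outside the bounded set $\mathcal{G}=\{d_{t_i}\le2\delta\}$. The event $\mathcal{S}$ of survival up to $t_f$ satisfies
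\be\label{incl}
\mathcal{T}_\delta\subset\mathcal{S}\subset\mathcal{T}_{3\delta}.
\ee

Let $Q$ be the law of the process with the same initial state, but with the rate of each collision multiplied by $e^{W(\eta^+)-W(\eta)}$. Let $\eta^-$ be defined as $\eta^+$ in Eq.~(\ref{coll}), with $\alpha^{-1}$ in place of $\alpha$, and set
\begin{align}
\K^+_l[\Psi]&=L^2f_l\Bigl[\int_0^1dz\,e^{\Psi(\eta^+)-\Psi(\eta)}-1\Bigr],\nonumber\\
\K^-_l[\Psi]&=L^2f_l\Bigl[\alpha^{-\beta-2}\int_0^1dz\,e^{\Psi(\eta^-)-\Psi(\eta)}-1\Bigr].\label{K}
\end{align}
The total jump rates are bounded on $\mathcal{G}$. On the event $\mathcal{S}$, the density of $Q$ with respect to $P$ is therefore
\be\label{M}
M=\exp\Bigl[W\big|_{t=t_f}-W\big|_{t=0}-\int_0^{t_f}Y\,dt\Bigr],\qquad Y=\partial_tW+\Eb\sum_l\K_l^+[W].
\ee

For $s\in\{-1,0,1\}$, give each trajectory of $Q$ that survives up to time $t$ the weight $\exp(s\int_0^tY)$. Let $g_t$ be the resulting density of $\eta(t)$, multiplied by the two bath densities. The ratio $u=g_t/\psi_t$ does not depend on the bath energies and vanishes outside $\mathcal{G}$. We will estimate
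\be
Z(t)=\int u^p\psi_t,\qquad p=1+q,
\ee
where $q=q(t)\in(0,1]$ is smooth. Initially $Z\le C_\epsilon$, and at the times $t_i$ it can only decrease. Between these times the forward equation has a bounded generator in $L^\infty(\mathcal{G})$, so $Z$ is differentiable.

\subsection{Evolution of the norm}

Write $u_+=u(\eta^+)$ and $\Delta A=A(\eta^+)-A(\eta)$. The forward equation gives
\be\label{Zdot}
\dot Z=pL^2\sum_l\int\psi f_l\int_0^1dz\,e^{\Delta W}(u\,u_+^q-u^p)+\int u^p\psi\,\bigl(psY-q\,\partial_t\ln\psi+\dot q\ln u\bigr).
\ee
For each pair we choose a test function $\phi_l(\eta)$ and use Young's inequality,
\be
p\,u\,u_+^q\le u^pe^{q\Delta\phi_l}+q\,u_+^p\,e^{-\Delta\phi_l}.
\ee
In the last term we take $\eta^+$ as the integration variable. The measure $f_l\,d\eta_l\,d\eta_{l+1}$ is proportional to $\Sigma_l^{\beta+1}d\Sigma_l$ times the uniform law of $\eta_l/\Sigma_l$. The change of variables thus exchanges this fraction with $z$ and produces the factor $\alpha^{-\beta-2}$ of Eq.~(\ref{K}). The result is
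\be\label{Zineq}
\dot Z\le\int u^p\psi\,(q\mathcal{V}+\dot q\ln u),
\ee
where, with $r=ps/q$,
\be\label{V}
\mathcal{V}=r\,\partial_tW-\partial_t\ln\psi+\Eb\sum_l\Bigl\{\frac{\K_l^+[W+q\phi_l]-\K^+_l[W]}{q}+\K^-_l[\ln\psi-W+\phi_l]-(1-r)\K_l^+[W]\Bigr\}.
\ee
No reversibility has been used, and the unknown function $u$ does not appear in $\mathcal{V}$.

In Appendix~\ref{apb} we construct test functions for which $\mathcal{V}$ has a pointwise upper bound. There are $C$ and $\delta_0\le1/3$, independent of $\epsilon$, with the following property. For $L\ge L_0(\epsilon)$ and all $t\le t_f$, $0<q\le1$ and $|r|\le2$, the $\phi_l$ can be chosen so that
\be\label{key}
\mathcal{V}(\eta)\le L\Bigl[r\int_0^1\Upsilon_0\,dx+C\bigl(|r|\,d_t+d_t^2+\epsilon\bigr)\Bigr]\qquad\text{whenever }d_t(\eta)\le3\delta_0,
\ee
where
\be\label{U0}
\Upsilon_0=\chi(\rho)(H'^2+\lambda'H')-\nu HR(\rho)+\rho\,\partial_tH .
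\ee
The condition $d_t\le3\delta_0$ allows single sites to carry energies of order $L$, and it also allows long stretches of almost empty sites. Equation (\ref{key}) covers these configurations too.

\subsection{Concentration around the history}

Take $s=0$, so that $r=0$, and $q(t)=e^{-\Lambda t}$. In terms of the probability density $\mu=u^p\psi/Z$, Eqs.~(\ref{Zineq}) and (\ref{key}) read
\be\label{gross}
\frac{d}{dt}\frac{\ln Z}{p}\le\frac qp\,CL\Bigl(\epsilon+\int\mu\,d_t^2\Bigr)-\frac{\Lambda q}{p^2}\int\mu\ln\frac\mu\psi .
\ee
By Jensen's inequality and Eq.~(\ref{tail}),
\be
\int\mu\ln\frac\mu\psi\ge\gamma L\int\mu\,d_t^2-\ln\int_{\mathcal{G}}\psi\,e^{\gamma Ld_t^2}\ge\gamma L\int\mu\,d_t^2-\ln(C_\epsilon L).
\ee
With $\Lambda=2C/\gamma$, the total coefficient of $\int\mu\,d_t^2$ in Eq.~(\ref{gross}) is not positive. Hence $Z^{1/p}\le e^{C\epsilon L}$ for large $L$. H\"older's inequality then yields
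\be\label{holder}
\int g_t\,\one\{d_t>\delta/8\}\le Z^{1/p}\Bigl(\int\psi_t\,\one\{d_t>\delta/8\}\Bigr)^{q/p}\le e^{-c\delta^2L},
\ee
provided that $\epsilon$ is a small enough multiple of $\delta^2$. We fix $\epsilon$ in this way. It is essential here that $\Lambda$ does not depend on $\epsilon$.

It remains to bound the killing probability. Killing at a time $t_i$, including $t=0$, is controlled by Eqs.~(\ref{tail}) and (\ref{holder}). The total jump rate on $\mathcal{G}$ is at most a power of $L$, so Eq.~(\ref{holder}) also controls killing by a jump from $\{d_t>\delta/8\}$. If instead $d_t\le\delta/8$, each site and each bulk pair has energy at most $\delta L/4+C$. A collision changes $d_t$ by at most $\Sigma_l/L$. It can therefore kill the process only if it involves a bath energy larger than $\delta L/2$, and such collisions have total rate at most $e^{-c\delta L}$ for large $L$. Altogether,
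\be\label{QS}
Q(\mathcal{S})\ge1-e^{-c\delta^2L}.
\ee
If $\rho$ solves Eq.~(\ref{pde}), then $H=0$ and $Q=P$. Equations (\ref{incl}) and (\ref{QS}), applied with $\delta/3$ in place of $\delta$, prove Eq.~(\ref{main1}).

\subsection{Weight of the history}

Now take $s=\pm1$ and $q=1$, so that $r=2s$. Equations (\ref{Zineq}) and (\ref{key}) give $d\ln Z/dt\le L(2s\int_0^1\Upsilon_0\,dx+C\delta)$. By the Schwarz inequality,
\be
E_Q\bigl[e^{s\int_0^{t_f}Ydt};\mathcal{S}\bigr]=\int g_{t_f}\le C_\epsilon Z(t_f)^{1/2}\le\exp\Bigl[sL\int_0^{t_f}\!dt\int_0^1\!dx\,\Upsilon_0+C\delta L\Bigr].
\ee
On $\mathcal{S}$, summation by parts shows that $|W-L\int_0^1H\rho\,dx|\le C\delta L$ for large $L$. Moreover, Eqs.~(\ref{Heq}) and (\ref{U0}) and an integration by parts give
\be
\frac{d}{dt}\int_0^1H\rho\,dx-\int_0^1\Upsilon_0\,dx=\int_0^1\chi(\rho)H'^2dx .
\ee
Inserting these facts in Eq.~(\ref{M}), we obtain
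\be\label{moments}
E_Q[M^{-s};\mathcal{S}]\le e^{L(-sI[\rho]+C\delta)},\qquad s=\pm1 .
\ee
Since $P(\mathcal{S})=E_Q[M^{-1};\mathcal{S}]$, the case $s=1$ is an upper bound on $P(\mathcal{S})$. The case $s=-1$ gives the matching lower bound, because $Q(\mathcal{S})^2\le P(\mathcal{S})\,E_Q[M;\mathcal{S}]$ and $Q(\mathcal{S})\to1$. Together with Eq.~(\ref{incl}), this proves Eq.~(\ref{main2}).

\section{Comparison with the local equilibrium approximation}\label{compare}

The coefficients of Ref.~\cite{PLH} are those of Eq.~(\ref{coef}) with $\kappa$ replaced by $\kappa_{\rm LE}$. By Eq.~(\ref{kappa}), the two constants agree if and only if $(\omega_0,\mathcal{D}F)_1=0$ for every local $F$. For $\beta=0,1$ this holds by Eq.~(\ref{orth}), since $\omega_0=\theta_0$. For the other exponents we use the argument of Ref.~\cite{Sasada}. The function $J=f_0\omega_0$ is antisymmetric in its two variables, and therefore
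\be
(\omega_0,\mathcal{D}J)_1=\sum_k\la J\,\tau_kJ\ra=\bigl\la\bigl(J-\la J|\eta_0\ra-\la J|\eta_1\ra\bigr)^2\bigr\ra .
\ee
The right side vanishes only if $\partial^2J/\partial\eta_0\partial\eta_1=0$. This derivative is proportional to $\beta(\beta-1)\Sigma_0^{\beta-2}\omega_0$. Hence
\be
\kappa<\kappa_{\rm LE}\qquad\text{for every }\beta\ge0\text{ other than }0\text{ and }1 .
\ee
For the same exponents the relation $D=\frac16\,dR/d\rho+R/(3\rho)$ of Ref.~\cite{PLH} fails. The noise amplitude measured there is the variance of the current in single collisions. It exceeds the mobility which enters the action (\ref{action}).

The discrepancy can be very small. For the hard-sphere exponent $\beta=1/2$, Eq.~(\ref{bounds}) becomes
\be
0.5831<\frac{2304}{175\,(32-3\pi)}\le\kappa<\frac7{12}<0.5834 .
\ee
This is consistent with the relative correction of order $10^{-4}$ estimated in Ref.~\cite{GG}. It also explains why the simulations of Ref.~\cite{PLH}, where $D$ was measured for $\beta=0,\frac12,1$, showed no deviation from local equilibrium.

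For strong nonlinearity the situation is different. Take $F=-\omega_0\one\{\min(\eta_0,\eta_1)>A\}$ with $A=\ln(\beta+3)$. Then
\be
\omega_0+\mathcal{D}F=\omega_0\one\{\min(\eta_0,\eta_1)\le A\}+\nabla_0\tau_1F+\nabla_0\tau_{-1}F .
\ee
Given $\Sigma_0$, the event in the first term has probability at most $2A/\Sigma_0$. The squared norm of this term is thus at most $A\la f_0\Sigma_0\ra/2=A$. Since $\la f_0\eta_1^2\ra=2(\beta+3)/3$ and $\la f_0\ra\le1$, each of the other two terms has squared norm at most $\la f_0(\eta_1^2+\eta_2^2)\one\{\eta_2>A\}\ra/4\le2/3$. Consequently
\be\label{large}
\kappa\le\bigl[2+\sqrt{\ln(\beta+3)}\,\bigr]^2,\qquad\lim_{\beta\to\infty}\frac{\kappa}{\kappa_{\rm LE}}=0 .
\ee

The correction shows up directly in the profiles. For $T_\pm=T$, Eq.~(\ref{pde}) has the steady solution
\be
\rho(x)=T\left[\frac{\cosh[(x-\frac12)/x_0]}{\cosh[1/(2x_0)]}\right]^{1/(\beta+1)},\qquad x_0^2=\frac{\kappa}{\nu(\beta+1)} .
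\ee
This has the form found in Ref.~\cite{PLH}, with a boundary layer which is thinner by the factor $(\kappa/\kappa_{\rm LE})^{1/2}$. By Eq.~(\ref{main1}), a chain prepared with this profile keeps it over any finite macroscopic time. When $\nu>0$ and $\beta\ne0,1$, the profile computed with $\kappa_{\rm LE}$ has $I>0$. By Eq.~(\ref{main2}), it is kept only with an exponentially small probability.

\section{Summary and conclusions}\label{concl}

We have obtained the macroscopic description of the nonlinear dissipative KMP chain without assuming local equilibrium at positive times. The energy density follows the reaction-diffusion equation (\ref{pde}), and every regular history has the weight (\ref{action}). In this sense the current noise is Gaussian, the dissipation has no noise of its own, and the Einstein relation holds far from equilibrium, as proposed in Ref.~\cite{PLH}. The diffusivity and the mobility, however, are fixed by the variational constant (\ref{kappa}).

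The results concern one dimension, power-law rates with $\beta\ge0$, finite macroscopic times, and tubes around smooth positive histories. We have not proved a large deviation principle on the whole path space, where singular trajectories may matter \cite{Heydecker}. Nor have we proved a central limit theorem, or a statement about the invariant measure. For collision rates which are not powers, the scaling used here to obtain correctors at all densities and the smoothness of $D$ would have to be replaced by other arguments.

\appendix

\section{Corrected current and gradient fields}\label{apa}

\subsection{Elastic dynamics in a finite block}\label{apa1}

Consider the sites $1,\dots,n$, with $n\ge2$ and mean energy $\bar\eta$, and let $\mathcal{E}_n(v)=\sum_{l=1}^{n-1}\la f_l(\nabla_lv)^2\ra$. In equilibrium, $\eta/\bar\eta$ is uniform on a simplex and independent of $\bar\eta$. Sasada's theorem (Ref.~\cite{gap}, Theorem 1) states that the spectral gap of $\sum_{l=1}^{n-1}f_l\nabla_l$ on the shell of mean energy $\bar\eta$ is at least $\bar\eta^\beta/(Cn^2)$, with $C$ depending only on $\beta\ge0$. Thus
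\be\label{gapineq}
\bigl\la\bar\eta^\beta(v-\la v|\bar\eta\ra)^2\bigr\ra\le Cn^2\mathcal{E}_n(v).
\ee

We also need bounded solutions of the Poisson equation
\be\label{poisson}
\sum_{l=1}^{n-1}f_l\nabla_lv=A,\qquad\la A|\bar\eta\ra=\la v|\bar\eta\ra=0 .
\ee
They follow from a sweeping argument; a similar one is used in Ref.~\cite{PDZ}. Work on the shell of total energy one. A collision of pair $l$ resamples $S_l=\eta_1+\dots+\eta_l$ uniformly in $[S_{l-1},S_{l+1}]$. Some site $k$ has energy at least $1/n$. Let the pairs $k-1,\dots,1$ collide in this order with $z\ge1/2$, and then the pairs $1,\dots,n-1$ with $z\le1/(2n)$. Afterwards $S_{n-1}\le1/2$. Finally let the pairs $n-1,\dots,1$ collide. The outcome of this last sweep has density at least one on the set $3/4\le S_1\le\dots\le S_{n-1}\le1$.

All the colliding pairs in this sequence have energy at least $2^{-n-1}/n$, and the total rate on the shell is bounded. The law at time one therefore dominates a fixed positive measure, whatever the initial state. By Doeblin's theorem the semigroup decays exponentially, in the supremum norm, on functions of zero mean. Its time integral solves Eq.~(\ref{poisson}). After rescaling we have, on each shell,
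\be\label{doeblin}
\sup|v|\le C_n\,\bar\eta^{-\beta}\sup|A| .
\ee
The generator is a bounded operator on the continuous functions of the shell, so $v$ is continuous for $\bar\eta>0$ if $A$ is.

\subsection{The cost of a gradient}

Let $v=v_n$ solve Eq.~(\ref{poisson}) with $A=h_n-h_1=\sum_{l=1}^{n-1}f_l\theta_l$. It is continuous and homogeneous of degree one. We claim that $\kappa_n=\mathcal{E}_n(v_n)/n$ satisfies
\be\label{dual}
\limsup_{n\to\infty}\kappa_n\le\kappa .
\ee
We pass to a subsequence along which $\kappa_n$ tends to its upper limit $\kappa_*$. Multiplying Eq.~(\ref{poisson}) by $v$ and averaging gives
\be\label{energy}
n\kappa_n=\sum_{l=1}^{n-1}\la f_l\theta_l\nabla_lv\ra ,
\ee
so $\kappa_n\le\|\theta_0\|_1^2$. Homogeneity and $\la\bar\eta^2\ra\le\la\bar\eta^{\beta+2}\ra$ imply $\la v^2\ra\le\la\bar\eta^\beta v^2\ra$. Equation (\ref{gapineq}) then gives $\la v^2\ra\le Cn^3$.

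We turn $v$ into a trial function for Eq.~(\ref{kappa}) by averaging out the two ends of the block. Write $v_{i,j}=\la v|\eta_i,\dots,\eta_j\ra$. The increments $\Delta_j=v_{1,j}-v_{1,j-1}$ are orthogonal, so $\sum_j\la\Delta_j^2\ra\le Cn^3$. Fix a small $\varepsilon>0$ and an integer $\ell\ge\beta+1$. There is then a site $j\in[(1-2\varepsilon)n,(1-\varepsilon)n]$ with
\be\label{pigeon}
\sum_{k=j-1}^{j+\ell}\la\Delta_k^2\ra\le C_\varepsilon n^2 .
\ee
We choose $i\in[\varepsilon n,2\varepsilon n]$ in the same way for the reflected block.

Because the rates are unbounded, we need the weighted estimate
\be\label{weighted}
\la\eta_j^\beta\Delta_j^2\ra\le C_\varepsilon n^2 .
\ee
To prove it, let $G=\Delta_j+\dots+\Delta_{j+\ell}$ and $S=\eta_j+\dots+\eta_{j+\ell}$. Split $G=\bar G(S)+\tilde G$, where $\bar G$ is the conditional average given $S$ and $\eta_1,\dots,\eta_{j-1}$. The increment $\Delta_j$ is the average of $G$ over $\eta_{j+1},\dots,\eta_{j+\ell}$. The contribution of $\tilde G$ to Eq.~(\ref{weighted}) is controlled by $\la S^\beta\tilde G^2\ra$. This is at most $C\mathcal{E}_n(v)\le Cn$, by Eq.~(\ref{gapineq}) on $\ell+1$ sites and Jensen's inequality. For $\bar G$, the Schwarz inequality gives
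\begin{align}
\int_0^\infty\!dx\,x^{\ell-1}e^{-x}\Bigl[\int_0^\infty\!dx'\,x'^{\ell-1}e^{-x'}\bar G(x+x')\Bigr]^2
&\le C\int_0^\infty\!dx\int_0^\infty\!dx'\,x^{\ell-1}e^{-x-x'}\bar G(x+x')^2\nonumber\\
&=\frac C\ell\int_0^\infty\!dS\,S^\ell e^{-S}\bar G(S)^2 .
\end{align}
After averaging over $\eta_1,\dots,\eta_{j-1}$, the last expression is at most $C\la G^2\ra$. Since $x^\beta\le1+x^{\ell-1}$, Eq.~(\ref{weighted}) follows from Eq.~(\ref{pigeon}).

Now take $F_n=v_{i,j}/n$. Then
\be
\mathcal{D}F_n=\xi_n+\nabla_0U_n+(\text{left boundary term}),\qquad\xi_n=\frac1n\sum_{l=i}^{j-1}\tau_{-l}\nabla_lv_{i,j},
\ee
where $U_n=\tau_{-j}(v_{i,j}-v_{i,j-1})/n$. For the bulk term, Jensen's inequality and the Schwarz inequality applied to the terms missing from Eq.~(\ref{energy}) give
\be\label{bulk}
\|\xi_n\|_1^2\le\kappa_n,\qquad(\theta_0,\xi_n)_1\ge\kappa_n-C\sqrt\varepsilon .
\ee
The function $U_n$ does not depend on $\eta_1$. By Eqs.~(\ref{pigeon}) and (\ref{weighted}), $\|\nabla_0U_n\|_1^2\le C\la(1+\eta_0^\beta)U_n^2\ra\le C_\varepsilon$.

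Next we identify the limit of this boundary term. Both $U_n$ and $\tilde U_n=\tau_{-j}(v_{i,j-1}-v_{i,j-2})/n$ are bounded in mean square. Along a subsequence they converge weakly to functions $U$ of $(\eta_k)_{k\le0}$ and $\tilde U$ of $(\eta_k)_{k\le-1}$. For fixed $l\le-2$ and large $n$ we have $\la f_l(\nabla_lU_n)^2\ra\le4\mathcal{E}_n(v)/n^2\to0$, and so $\nabla_lU=0$. Hence $U$ is invariant under finite permutations of $\eta_{-1},\eta_{-2},\dots$. By the Hewitt-Savage law it depends only on $\eta_0$. In the same way $\tilde U$ depends only on $\eta_{-1}$.

The same estimate for the pair $-1$ gives $\nabla_{-1}(U+\tilde U)=0$. Thus $U(\eta_0)+\tilde U(\eta_{-1})$ is a function of $\eta_{-1}+\eta_0$. The distributional derivatives of $U$ and $\tilde U$ must then equal a common constant, so $U$ is affine and $\nabla_0U$ is a multiple of $\omega_0$. The sequence $\nabla_0U_n$ is bounded in $\|\cdot\|_1$, and bounded functions supported where $\Sigma_0$ is bounded are dense for this norm. It therefore converges weakly to $\nabla_0U$ for the product $(\cdot,\cdot)_1$ as well. The left boundary term is treated by reflection.

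A closed subspace is weakly closed. Any weak limit $\xi$ of $\xi_n$ along this subsequence is therefore the sum of a multiple $a\omega_0$ and a norm limit of functions $\mathcal{D}F$. By Eqs.~(\ref{kappa}), (\ref{orth}) and (\ref{hdef}), $\|\xi\|_1^2\ge a^2\kappa$ and $(\theta_0,\xi)_1=a\kappa$. With Eq.~(\ref{bulk}),
\be
\kappa_*-2C\sqrt\varepsilon\le2(\theta_0,\xi)_1-\|\xi\|_1^2\le(2a-a^2)\kappa\le\kappa .
\ee
Letting $\varepsilon\to0$ proves Eq.~(\ref{dual}).

\subsection{Derivation of Eqs.~(\ref{div}) and (\ref{corr})}

For functions of a fixed set of sites, $\|\mathcal{D}F\|_1$ is bounded by a polynomially weighted mean-square norm of $F$. We can thus choose a smooth, compactly supported $F_0$ with $\|\omega_0+\mathcal{D}F_0\|_1^2\le\kappa+\epsilon/2$. On the block $1,\dots,m$ define the homogeneous function
\be
G(\eta)=\bar\eta\sum_k(\tau_kF_0)(\eta/\bar\eta),
\ee
where the sum runs over the translates which fit in the block. (Normalization by a block temperature is also used in Ref.~\cite{PDZ}.) Let $\varphi(\bar\eta)$ equal one for $\bar\eta\le2K$, vanish for $\bar\eta\ge3K$, and be linear in between. We set
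\be
F=\frac{\varphi\,G}{m-1},\qquad\zeta^l=\frac{\varphi\,(\nabla_lv_m-\theta_l)}{m-1}.
\ee
Collisions inside the block preserve $\varphi$, so Eq.~(\ref{div}) follows from the definition of $v_m$.

Since $F_0$ has compact support, direct differentiation shows that the partial derivatives of $G$ and $\varphi G$ are bounded uniformly in $m$. Thus $F$ is Lipschitz, and the two pairs that straddle the ends of the block contribute $O(\Sigma_0/m)$ to $\hat\omega$. Apart from this error, both $\hat\omega$ and $\hat\theta$ have the form
\be\label{form}
\frac1{m-1}\sum_{l=1}^{m-1}\tau_{-l}\bigl[\varphi A_l+(1-\varphi)A^0_l\bigr],
\ee
with $(A_l,A_l^0)=(\omega_l+\nabla_lG,\omega_l)$ and $(\nabla_lv_m,\theta_l)$, respectively. All these functions are homogeneous of degree one. By convexity and the independence of $\bar\eta$ and $\eta/\bar\eta$, the squared norm of (\ref{form}) at density $y$ is at most
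\be
y^{\beta+2}\Bigl[\frac1{m-1}\sum_l\la f_lA_l^2\ra+\|A_0^0\|_1^2\,\frac{\la(1-\varphi)\bar\eta^{\beta+2}\ra_y}{\la\bar\eta^{\beta+2}\ra_y}\Bigr].
\ee
The last quotient is at most one, and it tends to zero as $m\to\infty$, uniformly for $y\le K$. For $\hat\theta$, the first term has upper limit at most $\kappa$, by Eq.~(\ref{dual}). For $\hat\omega$, it tends to $\|\omega_0+\mathcal{D}F_0\|_1^2$ by dominated convergence, since $\bar\eta\to1$ and $|\nabla_lG|/\Sigma_l$ is bounded. For large $m$ this proves the upper bounds on $\|\hat\omega\|_y^2$ and $\|\hat\theta\|_y^2$ in Eq.~(\ref{corr}).

For the cross product, note that $\tau_l\hat\omega=\nabla_lA$ for all $1\le l<m$, with the single function $A=\sum_{k=1}^mk\eta_k+\sum_{|k|\le m}\tau_kF$. By Eq.~(\ref{div}), $\sum_l\la f_l\zeta^l\nabla_lA\ra_y=0$. Equations (\ref{orth}) and (\ref{hdef}) then give $(\hat\theta,\hat\omega)_y=\chi(y)$ exactly. Finally, $\|\hat\omega\|_y^2+\|\hat\theta\|_y^2\ge2(\hat\theta,\hat\omega)_y=2\chi(y)$ turns the two upper bounds into the required lower bounds.

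\section{The pointwise bound}\label{apb}

Here we prove Eq.~(\ref{key}). The construction involves a constant $\Theta\ge1$ and a block length $n$. The parameters are chosen in the order $\Theta$, $\epsilon$, $n$, $L$. Until $\Theta$ is fixed, the constants $C$ do not depend on it, while the constants $C_\epsilon$ may. Neither depends on $n$. All estimates are uniform in $t$, $q$ and $r$.

\subsection{Choice of the test functions}

Put $3\delta_0=1/\Theta$ and consider a configuration with $d_t\le1/\Theta$. For large $L$, each bulk pair has $\Sigma_l\le3L/\Theta$. We define
\be
B=\lambda+(2-r)H,\qquad a_l=\frac\Theta L\sum_{k=1}^{l-1}(\eta_k-\rho_k),\qquad b_l=B'_l+a_l .
\ee
Then $|a_l|\le\Theta d_t\le1$. The coefficient $b_l$ depends neither on the baths nor on the sites $k\ge l$. The test functions are
\be\label{phi}
2L\phi_l=L\nabla_lX[B]-b_l\theta_l-\sum_{k=1}^{L-m-2}b_k\,\tau_k\zeta^{l-k}-\frac{\pi_l+w_l}{L},
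\ee
where $\zeta^j=0$ unless $1\le j<m$. For bulk pairs $\pi_l=\Theta f_l^{-1}\nabla_l(\eta_lh_{l+1})$, and for the two boundary pairs $\pi_l=w_l=0$. The $w_l$ are specified in Sec.~\ref{apb3}. They satisfy $\Pi_lw_l=0$ and are bounded uniformly in $L$, so we may assume $|w_l|\le L$. Thus $\Pi_l\phi_l=0$. Since $|\pi_l|\le C\Theta\Sigma_l^2\le CL\Sigma_l$, we have
\be\label{size}
|L\phi_l|+|L\nabla_lW|+|L\nabla_l\ln\psi|\le C\Sigma_l+C_\epsilon ,
\ee
both at $\eta$ and at the configurations $\eta^\pm$ of pair $l$.

Up to a constant, each argument $\Psi$ in Eq.~(\ref{V}) is of the form $X[A]$ plus a multiple of $\phi_l$. With $\xi=L\nabla_l\Psi$, the Lipschitz property of $F$ gives
\be\label{incr}
\Psi(\eta^\pm)-\Psi(\eta)=\frac{\xi(\eta^\pm)-\xi(\eta)}{L}\mp\frac{\nu A_l\Sigma_l}{2L^2}+O\Bigl(\frac{C_\epsilon\Sigma_l}{L^3}\Bigr),\qquad\int_0^1dz\,\xi(\eta^\pm)=0 .
\ee
The second identity is exact, because $\Pi_l\xi=0$ at every value of the pair energy. We now expand the exponentials in Eq.~(\ref{V}). The first term in the braces equals $L^2f_l\int_0^1dz\,e^{\Delta W}(e^{q\Delta\phi_l}-1)/q$, so its expansion is uniform in $q$. The braces take the form
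\be\label{split}
-L^2f_l\bigl(2\phi_l-\nabla_lX[B]\bigr)+N_l,\qquad|N_l|\le Cf_l(\Sigma_l+C_\epsilon)^2e^{C\Sigma_l/L},
\ee
where the first term collects the contributions linear in $\xi$, and the bound follows from Eqs.~(\ref{size}) and (\ref{incr}).

We sum the linear terms over $l$. The $\zeta^j$ drop out by Eq.~(\ref{div}), which leaves $L\sum_lb_l(h_{l+1}-h_l)+\sum_lf_l(\pi_l+w_l)$. With $\Phi_l=\Phi(\rho_l)$, summation by parts gives
\be
\Eb\sum_{l=0}^{L-1}b_l(h_{l+1}-h_l)=\sum_{l=0}^{L-1}b_l(\Phi_{l+1}-\Phi_l)-\sum_{l=0}^{L-2}(b_{l+1}-b_l)(h_{l+1}-\Phi_{l+1}).
\ee
The end terms vanish because $\Eb h_0=\Phi_0$ and $\Eb h_L=\Phi_L$. Therefore
\be\label{Vsum}
\mathcal{V}\le\sum_{l=1}^{L-2}(V_l+f_lw_l)+C\bigl(\Sigma_1^{\beta+2}+\Sigma_{L-2}^{\beta+2}\bigr)+C_\epsilon ,
\ee
with
\begin{align}
V_l={}&N_l+Lb_l(\Phi_{l+1}-\Phi_l)-L(b_{l+1}-b_l)(h_{l+1}-\Phi_{l+1})+f_l\pi_l\nonumber\\
&+r\,\eta_l\,\partial_tH_l+(\eta_l-\rho_l)\,\partial_t\lambda_l .\label{Vl}
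\end{align}
The last two terms of Eq.~(\ref{Vsum}) bound $\Eb N_0$, $\Eb N_{L-1}$, the remaining terms at the two ends, and the time derivatives of the second sum in Eq.~(\ref{XA}). We include $C\Sigma_1^{\beta+2}$ in $V_1$ and $C\Sigma_{L-2}^{\beta+2}$ in $V_{L-2}$.

The weights $a_l$ control the large energies. We have $L(b_{l+1}-b_l)=B_l''+\Theta(\eta_l-\rho_l)+O(1/L)$, so Eq.~(\ref{Vl}) contains the combination
\be
-\Theta\,\eta_lh_{l+1}+f_l\pi_l=-\Theta\,\Pi_l(\eta_lh_{l+1})=-\Theta c_*\Sigma_l^{\beta+2},
\ee
where $c_*>0$ depends only on $\beta$. The other terms are bounded by $C\Sigma_l^{\beta+2}+C_\epsilon(1+\Sigma_l^{\beta+1})$. If $\Theta c_*\ge C+2$, it follows that
\be\label{upper}
V_l\le C_\epsilon-\Sigma_l^{\beta+2},\qquad1\le l\le L-2 .
\ee

\subsection{Equilibrium average of the local terms}

Consider a pair at distance more than $m+2$ from the ends, and suppose that the energies within distance $m+1$ of it stay bounded as $L\to\infty$. Then $V_l-\tau_l\hat V\to0$ uniformly. Here $\hat V$ is a continuous local function which depends continuously on the parameters $x=l/L$, $a=a_l$, $t$, $q$ and $r$. Indeed, $L(\Phi_{l+1}-\Phi_l)\to-\lambda'\chi(\rho)$, and the terms $\pi_l$ and $w_l$ disappear from $L\phi_l$. By Eq.~(\ref{incr}) and the continuity of $\hat\omega$ and $\hat\theta$, the contribution of $N_l$ to $\hat V$ is
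\be
\frac{f_0}2(1+\Pi_0)\Bigl\{2H'\hat\omega\hat\phi+q\hat\phi^2+\bigl[\hat\phi-(\lambda'+H')\hat\omega\bigr]^2-(1-r)H'^2\hat\omega^2\Bigr\}+\frac{\nu f_0}2\bigl[\beta+2-(\lambda+rH)\Sigma_0\bigr],
\ee
where $2\hat\phi=B'\hat\omega-(B'+a)\hat\theta$.

We average $\hat V$ at an arbitrary density $y$. The quadratic terms are given by Eq.~(\ref{corr}), while $(\beta+2)\la f_0\ra_y=2y^\beta$ and $\la f_0\Sigma_0\ra_y=2y^{\beta+1}$. The result is
\be\label{avg}
\la\hat V\ra_y\le\Upsilon(y,a)-\Theta(y-\rho)[\Phi(y)-\Phi(\rho)]+Cy^{\beta+2}\bigl(\epsilon+\one\{y>K\}\bigr),
\ee
with
\begin{align}
\Upsilon(y,a)={}&\chi(y)\bigl(\lambda'^2+2\lambda'H'+rH'^2+a\lambda'+pa^2/4\bigr)-(B'+a)\lambda'\chi(\rho)-B''[\Phi(y)-\Phi(\rho)]\nonumber\\
&+\nu y^\beta\bigl[1-(\lambda+rH)y\bigr]+r\,y\,\partial_tH+(y-\rho)\,\partial_t\lambda .
\end{align}
Substitution shows that $\Upsilon(\rho,0)=r\Upsilon_0$, with $\Upsilon_0$ as in Eq.~(\ref{U0}). For $r=0$,
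\be
\partial_y\Upsilon(\rho,0)=\frac{d\chi}{d\rho}\,\lambda'(\lambda'+2H')-D(\rho)(\lambda''+2H'')-\nu\rho^{\beta-1}+\partial_t\lambda=0 ,
\ee
where we have used Eq.~(\ref{Heq}), $\partial_t\lambda=-\partial_t\rho/\rho^2$ and $\chi=\rho^2D$. Since $\Upsilon(y,0)$ is affine in $r$, in general $\partial_y\Upsilon(\rho,0)=r\Upsilon_1$ for a smooth field $\Upsilon_1(x,t)$.

Let $\Omega=(y-\rho)^2(1+y^\beta)$. The history is bounded away from zero and infinity, so for all $y\ge0$ the first-order Taylor remainder of $\Upsilon(y,0)$ around $y=\rho$ is at most $C\Omega$. The terms containing $a$ are $a\lambda'[\chi(y)-\chi(\rho)]+pa^2\chi(y)/4\le C(a^2+\Omega)$, because $|a|\le1$. The last term of Eq.~(\ref{avg}) is at most $C(\epsilon+\Omega)$, because $K=2\max\rho$. On the other hand, $(y-\rho)[\Phi(y)-\Phi(\rho)]\ge c\,\Omega$. We can therefore fix $\Theta$, independently of $\epsilon$, so large that both Eq.~(\ref{upper}) and
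\be\label{macro}
\la\hat V\ra_y\le r\Upsilon_0+r\Upsilon_1\,(y-\rho)+C(a^2+\epsilon),\qquad y\ge0,\quad|a|\le1,
\ee
hold. This also fixes $\delta_0$.

\subsection{Derivation of Eq.~(\ref{key})}\label{apb3}

The functions $w_l$ serve to replace the local terms by their averages. Divide the chain into blocks of $n\gg m$ consecutive sites, leaving out between $n$ and $2n$ sites at each end. A pair is \emph{inner} if all the sites within distance $m+1$ of it lie in one block. There are $O(mL/n+n)$ other pairs, and each of them has $V_l\le C_\epsilon$. We put $w_l=0$ for the pairs not contained in a block.

Consider a block with mean energy $y$, and freeze $x$ and $a$ at its first site. This value of $a$ does not depend on the energies in the block. Choose $K_1$, depending on $\epsilon$ but not on $n$ or $L$, such that $C_\epsilon-y^{\beta+2}\le r\Upsilon_0+r\Upsilon_1\,(y-\rho)$ for $y>K_1$, with $C_\epsilon$ from Eq.~(\ref{upper}).

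If $y>K_1$, we take $w_l=0$. By Eq.~(\ref{upper}) and Jensen's inequality, the sum of $V_l$ over the pairs of the block is at most $n(C_\epsilon-y^{\beta+2})$. It is thus bounded by $n$ times the right side of Eq.~(\ref{macro}).

If $y\le K_1$, all the energies in the block are at most $nK_1$. The sum of $V_l$ over its inner pairs then differs from $V_{\rm in}=\sum_{l\ {\rm inner}}\tau_l\hat V$ by a quantity which vanishes as $L\to\infty$. For $n^{-2}\le y\le K_1$, we take $w_l=\nabla_lv$, where $v$ solves Eq.~(\ref{poisson}) in the block with $A=\la V_{\rm in}|y\ra-V_{\rm in}$. By Eq.~(\ref{doeblin}) these functions are bounded uniformly in $L$, as required, and
\be
V_{\rm in}+\sum_{l\ {\rm in\ the\ block}}f_lw_l=\la V_{\rm in}|y\ra .
\ee
For $y<n^{-2}$ we take $w_l=0$. Every energy in the block is then below $1/n$, and the continuity of $\hat V$ gives the same identity up to an error $o(n)$.

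Given $y$, an equilibrium block is distributed as $y\eta/\bar\eta$, with $\eta$ drawn from $\la\cdot\ra_1$. As $n\to\infty$ we have $\bar\eta\to1$, and all the moments of $\eta_1/\bar\eta$ stay bounded. Since $\hat V$ is continuous and polynomially bounded, $\la V_{\rm in}|y\ra/n\to\la\hat V\ra_y$, uniformly for $y\le K_1$ and in the parameters.

Collecting all the blocks in Eq.~(\ref{Vsum}), and using Eq.~(\ref{macro}) and $|a|\le\Theta d_t$, we find
\be
\frac{\mathcal{V}}L\le\frac nL\sum_{\rm blocks}\bigl[r\Upsilon_0+r\Upsilon_1\,(y-\rho)\bigr]+C(d_t^2+\epsilon)+o(1).
\ee
The last term vanishes, uniformly in the configuration, when first $L\to\infty$ and then $n\to\infty$. We choose $n$, and then $L_0$, so that it is below $\epsilon$. The sum of $\Upsilon_0$ is a Riemann sum with error $O(n/L)$. Summation by parts and Eq.~(\ref{dist}) bound the contribution of $\Upsilon_1$ by $C|r|d_t+O(n/L)$. This proves Eq.~(\ref{key}).

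\end{document}
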